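# Knot Group Epimorphisms and Volume

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $k$ be a knot whose knot Floer homology in the top Alexander grading lies in a single Maslov parity. If the group of $k$ maps onto the group of a knot $k'$, then $\mathrm{vol}(k')\le\mathrm{vol}(k)$. Nothing is assumed about $k'$ or about the epimorphism. In particular, the inequality holds whenever $k$ is fibered, quasi-alternating or homogeneous, or has at most ten crossings.

**1. Introduction.** Let $E(k)$ be the exterior of a knot $k$, let $\pi k$ be its group, and let $\mathrm{vol}(k)$ be the total volume of the hyperbolic pieces of $E(k)$. Write $k\ge k'$ if $\pi k$ maps onto $\pi k'$. The two conjectures of Silver and Whitten [SW06] are now theorems. Only finitely many knots lie below a given one (Agol and Liu [AL12]), and none has larger genus (Sánchez-Peralta [SP26]). We consider the corresponding problem for volume, raised for peripheral epimorphisms in [SW08, Q6].

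**Question 1.1.** Does $k\ge k'$ imply $\mathrm{vol}(k)\ge\mathrm{vol}(k')$?

Gromov's inequality [Gr82] gives a positive answer when the epimorphism is induced by a proper map of nonzero degree. It says nothing when the longitude is killed. In that case [AL12] bounds $\mathrm{vol}(k')$ by the presentation length of $\pi k$, but not by $\mathrm{vol}(k)$. For the related order given by ribbon concordance, Agol and Ren [AR26] proved that volume is monotone among fibered knots.

We do not settle Question 1.1 for all knots. We answer it, for all $k'$ and all epimorphisms, under a computable condition on $k$ alone. The theorem is stated in §2. Determinants and sutured manifolds are treated in §3 and §4, the knot $k'$ in §5, and the knot $k$ in §6.

**2. Main result.** Floer homology has coefficients in $\mathbb F_2$. Let $g$ be the genus of $k$, and $a_g$ the coefficient of $t^g$ in its symmetrized Alexander polynomial.

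**Definition 2.1.** The knot $k$ is *coherent* if $\widehat{HFK}(k,g)$ lies in a single Maslov grading modulo 2. Equivalently, $\dim\widehat{HFK}(k,g)=|a_g|$.

**Theorem 2.2.** If $k$ is coherent and $k\ge k'$, then $\mathrm{vol}(k)\ge\mathrm{vol}(k')$.

**Corollary 2.3.** Question 1.1 has a positive answer if $k$ is a connected sum of knots each of which is fibered, quasi-alternating or homogeneous, or has at most ten crossings.

**Proof.** Fibered knots are coherent by [OS05], and quasi-alternating knots by [MO08]. Both numbers in Definition 2.1 are multiplicative under Murasugi sums of minimal genus surfaces [N06]. This covers connected sums and homogeneous knots [C89]. The remaining knots are covered by the tables in [BG12]. ∎

**Remarks 2.4.** (i) The proof expresses volume as a Fuglede–Kadison determinant. We replace $\pi k'$ by a free group, at negligible cost, by cutting iterated cyclic covers. We then pass from that free group to an approximation of $\pi k$ by adjoining free generators and taking finite covers. Neither operation lowers the normalized determinant.

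(ii) Several ideas are borrowed. Simplifying sutured manifolds in cyclic covers is the method of Gabai [G83] and Agol [A08]. Solving equations in towers goes back to Howie [Ho81]. Division rings were applied to knot group epimorphisms in [FL19] and [SP26]. Proposition 3.6 rests on the diamagnetic inequality for determinants [BFS79], and is analogous to the monotonicity of tree entropy [Ly05].

From now on $k$ is coherent, $k'$ is nontrivial, and $\phi:\pi k\to\pi k'$ is onto. Put $v=\mathrm{vol}(k)/3\pi$ and $v'=\mathrm{vol}(k')/3\pi$.

**3. Determinants.** We write $\det$ for the Fuglede–Kadison determinant, taken to be $0$ on noninjective operators; see [L02]. It is unchanged when the group is enlarged. Our coefficient groups $H$ are free groups or subgroups of knot groups. They are residually finite and locally indicable, and have the following properties.

**(A)** The ring $\mathbb ZH$ embeds in a division ring $\mathcal D_H$, over which rank equals von Neumann rank. For an epimorphism $\xi:H\to\mathbb Z$, elements of $\mathcal D_H$ expand as skew Laurent series over $\mathcal D_{\ker\xi}$, in either direction [JL20]. The rank over $\mathcal D_H$ of a matrix over $\mathbb ZH$ is at least the rank of its augmentation [SP26].

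**(B)** A square matrix over $\mathbb ZH$ that is invertible over $\mathcal D_H$ has determinant at least 1 [L02, Ch. 13].

We also use two standard inequalities. If $Q\ge K^*K$, then
$$\det(Q+K^*A^*AK)\le\det Q\cdot\det(1+A^*A).\tag{3.1}$$
If the rows of $A$ have $\ell^1$-norms $\ell_j$, then Hadamard's inequality gives
$$\log\det(1+A^*A)\le\textstyle\sum_j\log(1+\ell_j^2).\tag{3.2}$$

Complexes are finite, except for the infinite covers that we name, and need not be connected. Cochains are $\ell^2$-cochains on universal covers. Traces and logarithms of determinants are summed over components. For a finite list $W$ of edge paths, $J_W$ is the Fox Jacobian, which evaluates a 1-cochain on the lifts of these paths. We put $Q_W=J_W^*J_W$. Unions of lists keep repetitions.

**Definition 3.1.** Let $X$ be an aspherical 2-complex whose coboundary $d:C^1\to C^2$ has dense range. Set
$$h(X,W)=\log\det dd^*+\log\det(Q_W|\ker d),$$
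where $Q_W$ is restricted as a quadratic form. For a graph this is $\log\det Q_W$.

By (B), matrices invertible over $\mathbb ZH$ have determinant 1. Hence $h$ is invariant under homotopy equivalences that are bijective on vertices. We can therefore apply it to a 3-manifold with a finite set of base points.

**Lemma 3.2.** (i) Passing to an $m$-fold cover and to all lifts of $W$ multiplies $h$ by $m$.

(ii) If $X$ is a connected $m$-fold cover of $E(k')$ with one base point, and $\tau$ is an essential loop, then $h(X,\{\tau\})=mv'$. The same holds for $k$ and $v$.

(iii) Enlarging $W$ does not lower $h$. Adding a product of $\ell$ members of $W^{\pm1}$ raises it by at most $\log(1+\ell^2)$. Adding a pendant edge to both $X$ and $W$ leaves it unchanged.

(iv) Let $X^+$ be obtained from $X$ by identifying two disjoint subgraphs with $a$ edges each, all in $W$. If both spaces satisfy Definition 3.1 and $X\to X^+$ is $\pi_1$-injective, then $h(X^+,W)\le h(X,W)+a\log2$.

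**Proof.** Part (i) is the restriction formula. In (ii) we have $\det(\tau-1)=1$, so $h$ is $-2$ times the $L^2$-torsion. The torsion is $-1/6\pi$ times the volume [LS99]. Part (iii) follows from the definition, (3.1) and (3.2).

In (iv), identify the vertices and attach $a$ bigons. This adds rows $BJ_W$ to $d$, where $BB^*=2$. The change in $h$ is $\log\det B\Pi B^*$, where $\Pi$ projects onto the closure of $J_W(\ker d)$. ∎

**Lemma 3.3.** Let $W$ be a list of paths in a graph $T$. Let $d,K,J$ be matrices over $\mathbb Z\pi_1T$ with the same columns. Suppose that, over $\mathcal D$, the matrix $K$ maps $\ker d$ isomorphically onto the 1-cochains of $T$, and that $J=J_WK$ on $\ker d$. Then
$$h(T,W)\le\log\det(d^*d+J^*J).$$

**Proof.** Delete rows of $d$, keeping its kernel, until they are independent. Taking a Schur complement shows that the right side is at least
$$\log\det dd^*+\log\det(J^*J|\ker d)=2\log\det\tbinom dK+h(T,W).$$
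Now apply (B). ∎

The *size* of a vertex or edge is 1. The size of a path or 2-cell of length $\ell$ is $1+\log(1+\ell)$.

**Definition 3.4.** An *$\epsilon$-cover of degree $n$* of $(X,W)$ is a pair $(X^\flat,W^\flat)$ with a map $X^\flat\to X$, and with certain cells and paths called *good*, such that the following hold.

1. The good cells form a subcomplex immersed in $X$, with at most $n$ cells over each cell.
2. The good paths are distinct lifts of members of $W$ to this subcomplex.
3. Of the $n$ possible lifts of each cell and each member of $W$, at most $\epsilon n$ are missing in all.
4. The remaining cells and paths have total size at most $\epsilon n$.

Two observations will be used without comment. First, for small $\delta$, a $\delta$-cover of a fixed $\epsilon$-cover is a $2\epsilon$-cover. Second, changing the presentation of the fundamental groupoid of $X$ only multiplies $\epsilon$ by a constant. Indeed, each Tietze move can be performed in $X^\flat$ wherever the finitely many cells involved have good lifts. This fails at $O(\epsilon n)$ places, and it multiplies other lengths by a bounded factor.

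Let $P$ be a one-vertex 2-complex homotopy equivalent to $E(k)$, with an edge $t$ representing a meridian.

**Lemma 3.5.** Let $(X_j,W_j)$ be $\epsilon_j$-covers of $(P,\{t\})$ of degrees $n_j$, where $\epsilon_j\to0$. Suppose that $X_j$ has the fundamental groupoid of a graph $F_j$ on the same vertices. Then $\limsup h(F_j,W_j)/n_j\le v$.

**Proof.** Let $Q_j$ be the part of $d^*d+Q_{W_j}$ contributed by good 2-cells and good paths. For $0<\delta<1$, Lemma 3.3 with (3.1) and (3.2) gives
$$h(F_j,W_j)\le\log\det(\delta+Q_j)+C_\delta\,\epsilon_jn_j.$$
The $Q_j$ are uniformly bounded. A fixed word that is trivial in $\pi k$ has a van Kampen diagram, which lifts at all but $o(n_j)$ vertices. A nontrivial word never lifts to a null-homotopic loop. Hence the normalized spectral measures of the $Q_j$ converge to that of the operator $d^*d+Q_t$ of $P$.

The upper limit is therefore at most $\log\det(\delta+d^*d+Q_t)$. Since $\binom d{J_t}$ is square, this decreases to $h(P,\{t\})=v$ as $\delta\to0$. ∎

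Suppose now that some edges of a graph are designated *base edges*. Define $h^\circ$ as $h$ was defined, but using only cochains supported on lifts of base edges.

**Proposition 3.6.** Let $T$ be obtained from a graph $T^+$ by collapsing some loops that are not base edges. If $W$ is a list of paths in $T^+$ with image $\bar W$, then
$$h^\circ(T^+,W)\ge h^\circ(T,\bar W).$$

**Proof.** It suffices to prove this after adding $\delta>0$ to both operators. Constants $C$ depend only on $T^+$, $W$ and $\delta$.

A *state* is a finite cover $S$ of $T^+$, of degree $n$ say, with a set of *closed* edges. These are lifts of collapsed loops that are themselves loops. Let $S_0$ be $S$ with its closed edges collapsed. Let $Q$ be $\delta$ plus the form defined on $S_0$ by the lifts of $W$, and put $\Phi=n^{-1}\log\det Q$. All these operators have spectrum in $[\delta,C]$.

The state $S=T^+$, with all collapsed loops closed, gives the right side of the inequality. A state with no closed edge gives the left side. We open the edges gradually.

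*One edge.* In the universal cover of $S_0$, which is a tree, restore one closed edge at a single vertex $o$. Pass to the infinite cyclic cover of the result. The Fourier transform splits its operator into forms $Q_\zeta$, $|\zeta|=1$, on the original tree, with $Q_1=Q$.

Write cochains as $du$, where $u(o)=0$ and $u$ is constant along edges other than base edges. A path from $x$ to $y$ that crosses the restored edge algebraically $j$ times contributes $|\zeta^ju(y)-u(x)|^2$ to $Q_\zeta$. Only finitely many paths cross it. Let $\Omega$ be the set of their endpoints, taken modulo edges other than base edges, with the class of $o$ omitted.

Let $Q'$ be the sum of all the other terms, including the $\delta$ term, and put $\Lambda(a)=\min\{Q'(u):u|\Omega=a\}$. Since $Q'(|u|)\le Q'(u)$, the real symmetric matrix $\Lambda$ has nonpositive off-diagonal entries.

For large $c$, the Schur complement of $Q_\zeta$ on $\Omega$ is therefore $c(1-A_\zeta)$, where $\|A_\zeta\|<1$ and $|A_\zeta|\le A_1$ entrywise. Consequently
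$$\mathrm{Tr}(\log Q_\zeta-\log Q_1)=\sum_{j\ge1}\frac{\mathrm{tr}A_1^j-\mathrm{tr}A_\zeta^j}{j}\ge0.\tag{3.3}$$

*Distant edges.* Open $b$ closed edges of $S$, and regard the old and new forms as operators over the new fundamental group. Their difference has trace norm at most $Cb$. Thus, for any $C^1$ function $\psi$, the trace of $\psi(Q)$ changes by at most $Cb\sup|\psi'|$. The same estimate holds for $Q_\zeta-Q_1$, with $b=1$.

Given $\eta>0$, choose a polynomial $q$ with $|(q-\log)'|\le\eta$ on $[\delta,C]$. The diagonal entries of $q(Q)$ depend only on balls of some radius $R$, independent of the state. Suppose that $S_0$ has girth greater than $10R$, and that the $b$ edges are more than $10R$ apart. Then the change in the trace of $q(Q)$ is the sum, over these edges, of $\int\mathrm{Tr}(q(Q_\zeta)-q(Q_1))\,d\zeta$. By (3.3), $\Phi$ decreases by at most $C\eta b/n$.

*Iteration.* Replace $S_0$ by a finite cover of girth greater than $10R$, attaching closed loops at the lifted vertices. This does not change $\Phi$. Valences are bounded, so we can then open a separated set containing a fixed fraction of the closed edges.

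Repeat this. The numbers $b/n$ have bounded sum, so the total loss is at most $C\eta$. The density of closed edges tends to zero, so the trace estimate shows that $\Phi$ tends to the left side. Let $\eta\to0$. ∎

**4. Sutured manifolds and programs.** Sutured manifolds $(Y,R_-,R_+)$ are taut and balanced. The *rank* of $Y$ is $\dim SFH(Y)$, which is positive [J08].

We call $Y$ a *homology product* if $H_*(Y,R_-;\mathbb Q)=0$. By duality the same then holds for $R_+$, and each component of $Y$ has connected $R_\pm$. We call $Y$ *coherent* if $SFH(Y)$ lies in one parity. The Euler characteristic of $SFH(Y)$ is $\pm|H_1(Y,R_-)|$, or $0$ when that group is infinite [FJR11]. So a coherent $Y$ is a homology product, and $|H_1(Y,R_-)|$ is its rank.

An *atom* is a connected homology product that is reduced, horizontally prime and not a product, in the terminology of [J10]. We need four facts.

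**(S1)** The complement of a minimal genus Seifert surface for $k$ has $SFH\cong\widehat{HFK}(k,g)$ [J08].

**(S2)** A homology product can be cut along horizontal surfaces into layers, and then along incompressible product annuli, into products and atoms. Its Floer homology is the tensor product of theirs [J10, §§2, 5].

**(S3)** Let $Y$ be a connected homology product, and $0\ne\xi\in H^1(Y;\mathbb Z)$. There is a taut decomposition $Y\rightsquigarrow Y'$ along a surface $S$ dual to $\xi$, such that $S$ meets $R_\pm$ in arcs and each component of $S$ meets both. The group $SFH(Y')$ is a summand of $SFH(Y)$. It is a proper summand if $Y$ is an atom, since the Floer polytope of an atom has dimension $b_1(Y)$ ([J08, §4], [J10, §§4, 6]). If $\xi=0$ we take $S$ empty.

**(S4)** A taut pair $(Y,R_-)$ has vanishing $\ell^2$-Betti numbers [H23].

Juhász's decomposition isomorphisms are induced by identifications of generators that preserve local intersection signs. They therefore respect relative parity. Thus the manifold in (S1) is coherent, and coherence passes to the pieces in (S2) and (S3). All these pieces are $\pi_1$-injective.

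Up to homotopy, $Y$ is obtained from the graph $R_-$ by attaching equally many 1-cells and 2-cells. Let $V_Y$ be the square boundary matrix of the pair.

In (S3) we can choose the cells as follows. Attach to $R_-$ edges $e$ forming a spine of $(S,S\cap R_-)$. Then attach the cells of $(Y',R_-(Y'))$. Finally attach the cells $e\times I$, which glue the two sides of $S$.

The $\mathbb Z$-cover defined by $\xi$ is a chain of copies of $Y'$. We number them by *height*, so that each lift of $e\times I$ expresses a lift of $e$ as a path in the preceding copy. A union of finitely many consecutive copies is a *stack* of $Y$. In the cells just described, after rows and columns are multiplied by group elements,
$$V_Y=\begin{pmatrix}V_{Y'}&*\\0&1\end{pmatrix}+(\text{terms of lower height}).\tag{4.1}$$
This description also applies to a knot exterior with two meridional sutures, with $S$ a minimal genus Seifert surface.

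**Definition 4.1.** A *program* is a 2-complex $X$ built from a graph $I$ that contains all its vertices. One attaches coherent sutured manifolds in succession, each along a map of its $R_-$ to the part already built. The edges of $I$ are the *inputs*. We allow homotopy equivalences that fix $I$.

By (S2), the attached pieces may be taken to be atoms. Every program below maps to $E(k)$ so that its atoms are $\pi_1$-injective.

**Lemma 4.2.** Let $X$ be a program and $\xi\in H^1(X;\mathbb Z)$. For a suitable cell structure the following hold, with constants independent of $m$.

(i) After $O(1)$ 2-cells are deleted, the $m$-fold cyclic cover of $X$ is a program. Its inputs are the lifts of $I$ and $O(1)$ further edges.

(ii) The $\mathbb Z$-cover contains a program whose cells include those with heights in $[0,m]$ and lie within $O(1)$ of that range. Its inputs are lifts of $I$ and $O(1)$ further edges, each of height $O(1)$.

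In both cases, atoms on which $\xi\ne0$ are replaced by atoms of smaller rank. The others are replaced by copies of themselves.

**Proof.** Give each atom the cells described above. For (i), delete the cells $e\times I$ at one height in each atom. The edges $e$ at that height become inputs, and the $m$ copies of $Y'$ can be attached in order.

For (ii), use a stack of each atom, with its lowest edges $e$ as inputs. Shorten the interval of heights by a constant at both ends on passing from one atom to the next. The attaching maps then land in the part already built. ∎

**5. Cutting the target.** We show that coherence of $k$ forces the sutured pieces of $k'$ that we meet to be homology products. This supplies enough cohomology to cut $E(k')$ down to a graph.

Let $\mathcal D=\mathcal D_{\pi k'}$, and let $N$ be a possibly disconnected covering space of $E(k')$. If a sutured manifold $U$ maps to $N$, then $V_U$ is invertible over $\mathcal D$ in two cases: when $U$ is a homology product, by (A), and when the map is $\pi_1$-injective, by (S4). Only such $U$ are considered. Untwisted homology is rational.

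**Definition 5.1.** Let $\mathcal U$ be a finite family of connected sutured manifolds mapping to $N$. A connected $Y$ mapping to a component $N_0$ is *generated* by $\mathcal U$ if the entries of $V_Y^{-1}$ lie in the subring of $\mathcal D$ generated by $\mathbb Z\pi_1N_0$ and the entries of the $V_U^{-1}$, for the members $U$ mapping to $N_0$. For disconnected $Y$ we require this of each component.

A compact sutured submanifold $Y\subset N$ is *tame* if it is $\pi_1$-injective, satisfies $H_2(N,Y)=0$, and is generated by a family of coherent manifolds.

These subrings do not depend on the cell structures. A homology product and its family of atoms generate each other, because $V_Y$ can be chosen block triangular, with the atoms' matrices on the diagonal.

For $\xi\in H^1(N;\mathbb Q)$, let $N_\xi$ be the corresponding cover with deck group $\mathbb Q$. We scale $\xi$ to be integral on the finitely many compact spaces under discussion.

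**Lemma 5.2.** Let $Y$ be generated by $\mathcal U$.

(i) If the members of $\mathcal U$ are homology products, so is $Y$.

(ii) Decompose $Y$ and the members $U$ along surfaces dual to $\xi$, as in (4.1). Assume that $V_{Y'}$ and all $V_{U'}$ are invertible over $\mathcal D$. Then every stack of $Y$ in $N_\xi$ is generated by finitely many lifts of components of the $U'$.

**Proof.** (i) Linearizing sums and products gives $V_Y^{-1}=BA^{-1}C$. Here $A,B,C$ are matrices over the group ring, and $A$ is block triangular with diagonal blocks $V_U$ or 1. The matrix $\begin{pmatrix}A&C\\V_YB&1\end{pmatrix}$ has the same $\mathcal D$-rank as $A$.

Denote augmentation by a bar. Since $\bar A$ is nonsingular, (A) forces $\bar V_Y\bar B\bar A^{-1}\bar C=1$. So $\bar V_Y$ is nonsingular.

(ii) Expand in Laurent series toward lower heights. Let $\mathcal R$ be the ring generated by $\mathbb Z[\ker\xi]$ and all $\pi_1N_0$-conjugates of entries of the $V_{U'}^{-1}$. The series with coefficients in $\mathcal R$ form a ring. By (4.1) it contains the entries of each $V_U^{-1}$, and hence those of $V_Y^{-1}$. By (4.1) again, $V_{Y'}^{-1}$ is a block of the leading coefficient of $V_Y^{-1}$. Finally, the matrix of a stack is block triangular, with conjugates of $V_{Y'}$ and identity matrices on its diagonal. ∎

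**Lemma 5.3.** (i) In the infinite cyclic cover of $E(k')$, every stack of copies of the complement of a minimal genus Seifert surface is tame.

(ii) If $B\subset N$ is tame, so is every stack of $B$ in $N_\xi$.

(iii) Let a tame $B$ be generated by tame manifolds of rank at most $r$. For suitable $\xi$, every stack of $B$ is generated by tame manifolds each of which has rank less than $r$ or is an atom of rank $r$. If the original members of rank $r$ were atoms, then all the new members have rank less than $r$.

**Proof.** We first note that if $Y'$ is a homology product, then $H_2(Y',S)=0$ for each of the two copies of $S$. This holds because $R_\pm(Y')$ is obtained from that copy, up to homotopy, by attaching a graph. It follows that the $\mathbb Z$-cover of $Y$ has no second homology relative to any stack.

(i) Let $t'$ be a meridian of $k'$. Let $\mathcal R\subset\mathcal D$ be generated by $\mathbb Z\pi k'$, the entries of $\phi(V_{E(k)})^{-1}$, and the inverses of $\phi(t)-1$ and $t'-1$. Then $H_1(E(k);\mathcal R)=0$. Since $\phi$ is onto, $H_1(E(k');\mathcal R)=0$, and so $H_1(E(k'),t';\mathcal R)=0$. Thus $V_{E(k')}^{-1}$ has entries in $\mathcal R$.

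Expand in Laurent series as in Lemma 5.2(ii). The two additional inverses are geometric series of group elements. So the stacks are generated by lifts of the coherent manifold in (S1). Lemma 5.2(i) and the first paragraph finish the proof.

(ii) By (S3) and Lemma 5.2, $B'$ and its stacks are generated by coherent manifolds and are homology products.

Since $H_2(B)=0$, no compact complementary region has its whole boundary in $B$. So $(N,B)$ is homotopy equivalent to a relative 2-complex. Its second boundary map is injective over $\mathbb Q$, and hence over the rational group ring of any torsion-free abelian cover. Thus $N_\xi$ has no second homology relative to the preimage of $B$. The components of that preimage have $H_2=0$, so the same holds relative to the $\mathbb Z$-cover of $B$. Now apply the first paragraph.

(iii) Replace each member $Y$ of the family by its atoms. Let $U$ be one of them, lying in the layer $L$. Consider a component of $R_-(L)\setminus R_-(U)$ that misses $\partial R_-(L)$. It is not a disc, and $R_-(U)$ is connected. So it contains a nonseparating curve of $R_-(L)$. This curve is nonzero in $H_1(N)$, because $Y$ is tame.

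Choose $\xi$ nonzero on one such curve in each such component. Choose it also nonzero on each member that is itself an atom. This is possible because $H_1$ of a tame atom is nonzero and injects into $H_1(N)$.

Denote preimages in $N_\xi$ by tildes. The preimages of the subsurfaces just considered have no compact components, so $H_2(\tilde U\cup\tilde R_-(L),\tilde U)=0$. The pair $(N,U\cup R_-(L))$ has $H_2=0$, because the other pieces of $Y$ are homology products. As in (ii), this persists in the cover. Hence $H_2(N_\xi,\tilde U)=0$.

Decompose $U$ along $\xi$. Since $U$ is generated by $Y$, and so by coherent manifolds, the argument of (ii) shows that the lifts of the components of $U'$ are tame. Lemma 5.2(ii) shows that finitely many of them generate any given stack of $B$. The assertions about rank follow from (S3). ∎

**Proposition 5.4.** For every $\epsilon>0$ there are a program $X$ with inputs $I$, a list $W$ of paths in $X$, a map $f$ from $X$ to a graph $T$, and a list $J\supset f(I)$ generating the fundamental groupoid of $T$, with the following properties. The pair $(X,I\cup W)$ is an $\epsilon$-cover of $(P,\{t\})$ of some degree $n$, and
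$$h(T,J)\le\epsilon n,\qquad h(T,J\cup fW)\ge n(v'-\epsilon).$$

**Proof.** We construct successive covers $N$, tame manifolds $B^-\subset B^+\subset N$, programs $X$ and maps $f:X\to B^+$. The base points of $B^+$ lie in $R_-(B^+)$, and $f$ sends vertices to base points. We maintain three conditions.

(a) $(X,I\cup W)$ is an $\epsilon$-cover of $(P,\{t\})$ of degree $n$.

(b) There is a graph $\Theta\to B^-$ generating the fundamental groupoid of $B^-$. Its vertices are the base points of $B^-$, at most $\epsilon n$ in number. There is a map $g:\Theta\to X$ with $fg$ freely homotopic to $\Theta\to B^-\subset B^+$. Moreover $W=gW^-$ for a list $W^-$ with $h(B^-,W^-)\ge n(v'-\epsilon)$.

(c) There is a 2-complex $Z\to B^+$ of total size at most $\epsilon n$. It has a subcomplex $Z_0$ that contains all its vertices and presents the fundamental groupoid of $R_-(B^+)$. The nonconstant paths of $f(I)$ are edges of $Z$. Every $\mathcal D$-cocycle of $Z$ that vanishes on $Z_0$ vanishes on these edges.

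*The first stage.* Take the infinite cyclic covers. Since $\phi$ is onto, the 1-skeleton of $E(k')$ has a map to $E(k)$ whose composite with a map inducing $\phi$ is homotopic to the inclusion. Lifts of fixed maps and homotopies change heights by a bounded amount.

Let $B^-$ be a stack of $m$ Seifert surface complements. Let $X$ be the corresponding stack for $k$, lengthened by a constant at each end. Let $B^+$ be a stack for $k'$ that is longer by a further constant.

The inputs of $X$ are the lifts of $t$ and a spine of its lowest surface. Homotope $f$ so that it sends the lifts of $t$ to a single base point at the bottom of $B^+$. The other inputs map into a bounded stack at the bottom of $B^+$. A presentation of that stack gives $Z$, by (S4).

Give $B^-$ one base point on each end surface. Let $W^-$ consist of spines of these surfaces and a path of length $O(m)$ between the base points. Gluing the ends and applying Lemma 3.2 gives $h(B^-,W^-)\ge mv'-O(1)$. The list $W$ has size $O(\log m)$. So (a)–(c) hold for large $m$.

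*Later stages.* Choose $\xi$ for $B^+$ by Lemma 5.3(iii), and pull the $\mathbb Z$-cover back to all our spaces. Choose constants $1\ll c_1\ll c_2\ll c_3$, and then a large $m$. The new $B^-$ is a stack of length $m$ starting at height 0. The new $X$ is given by Lemma 4.2(ii) for the heights $[-c_1,m+c_1]$. The new $B^+$ is the stack with heights $[-c_3,m+c_3]$.

Add base points and spines on the two ends of $B^-$. Let the new $W^-$ consist of these spines, the lifts of the old $W^-$ that remain in the stack, and $O(1)$ bounded paths near the ends. Choose the last so that, after the ends are glued, each lift to the $m$-fold cyclic cover is a bounded product of members of the list.

By Lemma 3.2, the new value of $h(B^-,W^-)$ is at least $m$ times the old one, minus $O(1)$. The map $g$ lifts, and extends over $O(1)$ further edges. This preserves (a) and (b), with $\epsilon$ at most doubled.

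For (c), lift $Z$ over the heights $[-c_2,m+c_2]$. Complete the lift of $Z_0$, with $O(1)$ cells, to a presentation of the new $R_-$. Add a presentation of a bounded stack at the bottom of $B^+$, containing all heights up to $c_2$. Add also relators expressing in it the lifted edges of $Z$ in that range and the images of the new inputs. By (S4), a cocycle vanishing on the new $Z_0$ vanishes on all these edges.

At the previous stage, each edge of $f(I)$ was a $\mathcal D$-linear combination of boundaries of 2-cells of $Z$ and edges of $Z_0$. Expand the coefficients in Laurent series toward lower heights, and discard the cells that are too low to have been lifted. This expresses each lifted edge of $f(I)$ through lifted 2-cells, edges of the new $Z_0$, and edges in the bottom stack. So (c) persists. The new $Z$ has size at most $m$ times the old size, plus $O(1)$.

*Conclusion.* By Lemma 5.3(iii), the largest rank in a generating family for $B^+$ falls at least once in every two stages. There are no atoms of rank 1, by (S3). So, after a number of stages depending only on $k'$, the empty family generates $B^+$.

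Then $V_{B^+}$ is invertible over the integral group ring. Hence $R_-(B^+)\to B^+$ is onto on fundamental groups, and $B^+$ is homotopy equivalent to a graph $T$. So is $B^-$, since it is $\pi_1$-injective in $B^+$.

For each base point $b$ of $B^-$, attach a pendant input edge to $X$ at $g(b)$, and a corresponding edge to $T$ and $Z_0$. Extend $g$ and the paths of $W$ along these edges. Now $fg$ is injective on base points. Let $J$ consist of $f(I)$ and the edges of $Z_0$.

Let $K$ be the Jacobian, in $Z_0$, of the edges of $T$. By (c), a cocycle of $Z$ killed by $K$ vanishes on $J$. Delete columns corresponding to edges outside $J$ until no such cocycle remains, keeping $K$ onto. Lemma 3.3 and (3.2) now give $h(T,J)\le C\epsilon n$, with $C$ an absolute constant.

Finally, $H_1(B^-)\to H_1(T)$ is injective because $B^-$ is tame. It remains injective relative to base points. By (A), the Jacobian $K'$ in $T$ of a free basis for the groupoid of $B^-$ has independent rows. Complete it to a nonsingular square matrix $K''$ with rows coming from $J$. Then
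$$Q_{J\cup fW}\ge K''^*(Q_{W^-}\oplus1)K''.$$
By (B), $h(T,J\cup fW)\ge h(B^-,W^-)$. Rescaling $\epsilon$ completes the proof. ∎

**6. Towers.** Fix a prime $p>r=\dim\widehat{HFK}(k,g)$.

**Definition 6.1.** A *tower* is a sequence of graphs $T=T_0\leftarrow T_1\leftarrow\dots\leftarrow T_s$. Each arrow is either a regular covering whose deck group is a finite $p$-group, or the collapse of some loops. The *degree* of the tower is the product of the covering degrees. The edges lying over edges of $T$ are its base edges.

A *graded map* of a graph $A$, starting at level $i$, is a sequence of maps $A_j\to T_j$ for $j\ge i$, with $A_i=A$. Across a covering, $A_{j+1}$ is the pullback of $A_j$. Across a collapse, $A_{j+1}=A_j$, and the two maps agree after collapsing, up to homotopy fixing vertices. We write $\tilde A=A_s$.

Any map $A\to T_i$ has a *plain* graded extension, which uses none of the later loops. By Proposition 3.6 and multiplicativity, any graded list $W$ starting at level 0 in a tower of degree $d$ satisfies
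$$h^\circ(T_s,\tilde W)\ge d\,h(T,W).\tag{6.1}$$

A tower can be *refined* in four ways, and graded maps carry over to the refinement.

1. Attach new loops at the top.
2. Split a collapse into several.
3. Insert a covering at any level, and pull back everything above it.
4. Replace each attached loop $z$ by the $r!$-th power of a new loop.

To justify the last, note that the substitution is an isomorphism on $H_1(\,\cdot\,;\mathbb F_p)$, and so on pro-$p$ completions. The next covering therefore extends uniquely to the new graph, and the same reasoning applies at every later level. The resulting maps are bijective on vertices and on base edges. They are $\pi_1$-injective because free groups are residually $p$.

We also use the following consequence of normal forms in free products.

$(*)$ Let a graph map $\pi_1$-injectively to $T_s$. Add edges to it, and map each to an arbitrary path followed by a new loop used for no other edge. Then the enlarged map is $\pi_1$-injective.

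**Lemma 6.2.** Let $Y$ be a finite disjoint union of coherent sutured manifolds of rank at most $r$, and put $R=R_-(Y)$. Suppose that each component of $R$ has a graded map, null-homotopic at its starting level. Suppose also that $\tilde R\to T_s$ is $\pi_1$-injective and factors through a $\pi_1$-injective map of a graph $F$.

Given $\epsilon>0$, there is a refinement, of degree $d$ say, in which the graded maps extend over the 1-skeleton $Y^1$ and remain null-homotopic at their starting levels. Moreover, $\tilde Y^1$ is the good 1-skeleton of a complex $Y^\flat$ that covers $Y$, in the sense of Definition 3.4, with total error at most $\epsilon d$, and such that:

(i) the fundamental groupoid of $Y^\flat$ is freely generated by that of $\tilde R$ and a list $C$ of total size at most $\epsilon d$;

(ii) the top map extends to $Y^\flat$, and is $\pi_1$-injective on the union of $Y^\flat$ with the pullback of $F$;

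(iii) the images of the paths in $C$ cross base edges at most $\epsilon d$ times in all.

**Proof.** We induct on the largest rank. Products require nothing. By (S2), each component of $Y$ is a finite sequence of atoms. We may treat the first atoms of all components together, then the second atoms, and so on.

Later refinements preserve what has been built, replacing it by covers. A covering inserted below a starting level only replaces a component by copies. The injectivity hypothesis for later atoms follows from (ii), since they are $\pi_1$-injective in $Y$. So assume that all components are atoms.

Follow a component of $R$ up the tower. As long as it is null-homotopic, coverings replace it by disjoint copies, and we extend the map trivially over $Y$. Since $R$ is not simply connected, each copy becomes essential across some collapse $T_j\to T_{j-1}$.

Work through the collapses from bottom to top. A copy that is null-homotopic in $T_{j-1}$ lifts to its universal cover, and there it uses finitely many lifts of the attached loops. Insert a $p$-cover of $T_{j-1}$ in which, for every copy, these loops are distinct. Then split the collapse into collapses of single loops.

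Now each copy of $R$, when it first becomes essential, maps into a conjugate of the cyclic group generated by one loop $z$. It thus defines a nonzero class in $H^1(R;\mathbb Z)$. Since $|H_1(Y,R)|\le r$, the $r!$-th multiple of this class extends to a class $\eta\in H^1(Y;\mathbb Z)$. After a refinement of the fourth kind, $\eta$ extends the map over $Y$ at that level.

Only finitely many pairs $(Y,\eta)$ occur. Let $m$ be a large power of $p$. Immediately above each single-loop collapse, insert the $m$-fold cyclic covering dual to that loop. If an earlier insertion has replaced the loop by several lifts, use the covering dual to their sum.

Each copy of $Y$ is then replaced by its $m$-fold cyclic cover for $\eta$. Apply Lemma 4.2(i), deleting a fraction $O(1/m)$ of the 2-cells. Give each new input its plain graded extension, and follow each of its top lifts by a new loop. Injectivity is preserved by $(*)$. The new inputs have lengths bounded independently of $m$, so their contribution to (i) and (iii) is $O(1/m)$ times the degree.

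What remains is a finite sequence of atoms of smaller rank. Each lies in the kernel of $\eta$, so it is null-homotopic at the level just above the inserted covering. The induction hypothesis applies to these atoms in order, with errors as small as we please. ∎

**Proposition 6.3.** Let $X,I,W,f,T,J$ be as in Proposition 5.4. For every $\delta>0$ there is a $\delta$-cover $(X^\flat,W^\flat)$ of $(X,I\cup W)$, of degree $d$ say, with the fundamental groupoid of a graph $F$, such that
$$h(T,J\cup fW)\le h(T,J)+\frac{h(F,W^\flat)}d+\delta.$$

**Proof.** We begin by making every atom null-homotopic in $T$. Suppose that an atom has nontrivial image. Among the cyclically reduced loops conjugate into that image, let $c$ be the least number of pairs of positions occupying the same vertex.

Choose an integral class on $T$ that is nonzero on every embedded circle. Pass to its $m$-fold cyclic cover, with $m$ a large power of $p$, and apply Lemma 4.2(i). If the class is nonzero on the atom, the rank falls. Otherwise the loop realizing $c$ is not embedded, and its lifts separate the endpoints of an embedded subloop. So $c$ falls.

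The largest pair $(\text{rank},c)$ thus decreases lexicographically, and the process ends. The new inputs have arbitrarily small total length relative to the degree, both in $X$ and in $T$.

Next attach one loop for each input, and send the input to its former image followed by that loop. By $(*)$, the input graph now maps $\pi_1$-injectively. Apply Lemma 6.2 to the atoms in order. Each extension is null-homotopic at its starting level, and so agrees with $f$ there.

We obtain a tower of degree $d$ and a $\delta$-cover $X^\flat$ with a $\pi_1$-injective map to $T_s$. Its fundamental groupoid is free on a graph $F$ whose edges are the lifts $\tilde I$ and a list $C$. The size of $C$, and the number of base edges crossed by its image, are arbitrarily small multiples of $d$. The list $W$ is graded, with top list $\tilde W$. Give $J$ its plain grading, and put $W^\flat=\tilde I\cup C\cup\tilde W$.

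Restrict all Jacobians in $T_s$ to base edges. Let $K$ be the Jacobian of the edges of $F$. Its rows for $\tilde I$ are among those for $\tilde J$, so
$$K^*K\le Q:=Q_{\tilde J}+Q_C.$$
Since $J$ generates, $Q_{\tilde J}$ has a positive lower bound depending only on $(T,J)$. By (3.1) and (3.2), we can therefore arrange that
$$\log\det Q\le d\,h(T,J)+\delta d.$$

Let $A$ be the Jacobian of $\tilde W$ in $F$. By the chain rule, its Jacobian in $T_s$ is $AK$. Since $F\to T_s$ is $\pi_1$-injective, $\log\det(1+A^*A)=h(F,W^\flat)$. Now (6.1) and (3.1) give
$$d\,h(T,J\cup fW)\le\log\det(Q+K^*A^*AK)\le d\,h(T,J)+\delta d+h(F,W^\flat).\qquad∎$$

**Proof of Theorem 2.2.** Given $\epsilon>0$, apply Proposition 5.4. Then apply Proposition 6.3, with $\delta\le\epsilon$ so small that $(X^\flat,W^\flat)$ is a $2\epsilon$-cover of $(P,\{t\})$, of degree $nd$. We obtain
$$v'-\epsilon\le2\epsilon+\frac{h(F,W^\flat)}{nd}.$$
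Let $\epsilon\to0$. Lemma 3.5 gives $v'\le v$. ∎

**Remark 6.4.** Coherence is used only to ensure that the iterated sutured pieces of the Seifert surface complement of $k$ are rational homology products. For a general knot this fails; the Conway knot is an example. The class on $R$ in Lemma 6.2 then need not extend over $Y$, and the proof of Lemma 5.3(i) also breaks down. Question 1.1 remains open for such $k$.
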